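\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\defterm}[1]{\textbf{#1}}

\title{Unbalanced Clusters, Local Cuts, and\\ Near-Linear Query Algorithms for Symmetric Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chekuri and Quanrud used isolating cuts to find a nontrivial minimizer of a symmetric submodular function on $n$ elements with $\Ot(n^2)$ evaluations. For the cut function of a graph, $\Ot(n)$ evaluations are known to suffice. For general functions no subquadratic bound was known, even for a constant factor approximation.

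We give a randomized polynomial time algorithm that finds a $(1+\eps)$-approximate nontrivial minimizer of any symmetric submodular function with $n\,(\log n/\eps)^{O(1)}$ evaluations. The dependence on $n$ is optimal up to logarithmic factors, and there is no dependence on the range of the function. For integer valued functions with minimum value $\lambda$ we obtain an exact minimizer with $n\,((\lambda+1)\log n)^{O(1)}$ evaluations. The algorithm makes no call to submodular function minimization on more than $(\log n/\eps)^{O(1)}$ elements.
\end{abstract}

\section{Introduction}

We study the number of evaluations needed to find the global minimum cut of a symmetric submodular function. A function $f:2^V\to\mathbb{R}$ is \emph{submodular} if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B$, and \emph{symmetric} if $f(A)=f(V\setminus A)$ for all $A$. We subtract a constant so that $f(\emptyset)=0$, and then $f\ge 0$. A \emph{cut} is a set $X$ with $\emptyset\subsetneq X\subsetneq V$, and $\lambda(f)$ denotes the least value of a cut. The function is given by an evaluation oracle, and $n=|V|$. Examples include the cut functions of graphs and hypergraphs, the connectivity functions of matroids and polymatroids, and the mutual information between a group of random variables and the remaining ones. Queyranne \cite{Q} showed that $O(n^3)$ queries suffice to find a minimum cut. This is still the best published deterministic bound; see \cite{FW}.

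\smallskip\noindent{\bf Isolating cuts:}
Chekuri and Quanrud \cite{CQ}, and independently Mukhopadhyay and Nanongkai \cite{MN21}, extended the isolating cut technique of Li and Panigrahi \cite{LP} to symmetric submodular functions. This reduces the problem, with polylogarithmic overhead, to ordinary submodular function minimization (SFM). Together with the SFM algorithms in \cite{LSW,Jiang}, or the recent strongly polynomial one of Ene and Nguyen \cite{EN}, it gives $\Ot(n^2)$ queries. The known lower bounds for the symmetric problem are only linear \cite{GPRW,FW}. There are SFM algorithms with a near-linear number of queries and additive error \cite{CLSW,ALS}. Their error is a fraction of the \emph{maximum} value of $f$, which can be $\Omega(n\lambda(f))$ even for a bounded degree graph, so they do not approximate $\lambda(f)$.

\smallskip\noindent{\bf Cut queries:}
Rubinstein, Schramm and Weinberg \cite{RSW} examined graph cut functions as a test case for the oracle model. They found that $\Ot(n)$ queries suffice for the global minimum cut of a simple graph. The bound was extended to weighted graphs in \cite{MN20} and improved to $O(n)$ for simple graphs in \cite{AEG}. These algorithms sample edges of the hidden graph. Already for hypergraphs this is not possible, because different hypergraphs can have the same cut function. Chakrabarty and Liao \cite{CL} recently obtained subquadratic bounds for testing $k$-connectivity in two classes of hypergraphs. The question we address is whether a near-linear bound needs any such structure.

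\smallskip\noindent{\bf Expanders and hidden cuts:}
Another approach to minimum cut in graphs is to decompose the graph into expanders, which a small cut can divide only in a very unbalanced way \cite{KT,LP,Li,HLRW}. Cut-matching games extend to some classes of submodular cut functions \cite{COT}, but there is an obstacle in general. Svitkina and Fleischer \cite{SF} proved that the sparsest cut of a symmetric submodular function cannot be approximated within $o(\sqrt{n/\log n})$ with polynomially many queries. Thus no efficient algorithm can certify that a cluster expands. Our starting point is that the cuts hidden in their construction have value about $\sqrt n$ times that of a single element, while a minimum cut has value at most that of a single element.

\subsection{Contributions and Results}

Our main result is an approximation scheme with a near-linear number of queries.

\begin{theorem}\label{thm:main}
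Let $f$ be a symmetric submodular function on $n\ge2$ elements with $f(\emptyset)=0$, and let $\eps\in(0,1)$. There is a randomized polynomial time algorithm that makes $n\,(\log(2n)/\eps)^{O(1)}$ queries and with high probability returns a cut $X$ with $f(X)\le(1+\eps)\lambda(f)$.
\end{theorem}

Running time is counted in arithmetic operations. To our knowledge, no algorithm with $O(n^{2-c})$ queries, for a constant $c>0$, was known to achieve any constant ratio.

\begin{corollary}\label{cor:exact}
If $f$ is also integer valued, an exact minimum cut can be found with high probability with $n\,((\lambda(f)+1)\log (2n))^{O(1)}$ queries.
\end{corollary}

For the corollary, run the algorithm with $\eps=1/2$ to get a cut of value $\lambda'$, and run it again with $\eps=1/(\lambda'+2)$. Note that only the minimum value has to be small. The other values of $f$ are unrestricted.

\smallskip\noindent{\bf Optimality:}
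Any finite approximation ratio requires $\Omega(n)$ queries, by a simple argument. Let $n\ge3$, choose $v\in V$ at random, and let $f$ be the cut function of the single hyperedge $V-v$. Every cut has value $1$, except $\{v\}$ and $V-v$, which have value $0$. An algorithm with $q$ queries finds one of these with probability at most $(q+1)/n$.

\smallskip\noindent{\bf Hypergraph connectivity:}
Taking $\eps=1/(k+1)$, we can decide whether an arbitrary unweighted hypergraph is $k$-connected with $n\,(k\log n)^{O(1)}$ cut queries. The bounds in \cite{CL} are $\Ot(kn)$ for hypergraphs whose edges have bounded even size and $\Ot(kn^{1.5})$ for linear hypergraphs. Those algorithms depend more mildly on $k$ and also produce sparse certificates.

\smallskip\noindent{\bf Techniques:}
The proof has three parts.

First, we partition $V$ into clusters of small total value so that a fixed small cut is very unbalanced on each cluster. We play a cut-matching game \cite{KRV,KKOV} in which the matching player computes no flow. It samples pairs of elements according to second differences of $f$ along random orders. The resulting graph need not embed in $f$. We prove that a small cut with $q$ elements is nevertheless crossed by only about $q^{3/4}$ sampled pairs (Lemma~\ref{lem:crossing}), and any sublinear bound of this kind is enough.

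Second, we find small cuts inside a cluster with polylogarithmically many queries each (Lemma~\ref{lem:local}). This is an oracle counterpart of the local cut algorithms used for vertex connectivity \cite{FNSYY}. It lets us refine the clusters in the manner of Gusfield \cite{Gus}.

Third, we show that a minimum cut can split the refined parts of at most one cluster (Lemma~\ref{lem:two}). We divide the clusters into two groups, contract each group in turn, and recurse on both instances. The count of parts follows the idea behind Matula's $(2+\eps)$-approximation \cite{Mat}. Branching is what removes the factor $2$. A cluster that contains most of $V$ is handled separately, by trimming and uncrossing as in \cite{KT,SW,Li}.

\smallskip\noindent{\bf Limitations:}
We do not obtain an exact algorithm with a near-linear number of queries for arbitrary values, and we leave this open. Unlike the reduction in \cite{CQ}, our algorithm does not handle a prescribed set of terminals. The exponent in Theorem~\ref{thm:main} is large and we have not tried to reduce it.

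\medskip\noindent{\bf Organization:}
Section~\ref{sec:prelim} introduces the basic tools, with proofs of the standard ones deferred to Appendix~\ref{sec:app}. Section~\ref{sec:clusters} constructs the clusters and Section~\ref{sec:local} refines them. Section~\ref{sec:global} proves Theorem~\ref{thm:main}.

\section{Interactions, Restrictions, and Grids}\label{sec:prelim}

From now on $N$ is the size of the input, $L=\lceil\log_2 (2N)\rceil$, and $f$ is a symmetric submodular function with $f(\emptyset)=0$ on a set $V$ of $n\le N$ elements. We assume $\eps\ge1/N$, since otherwise Queyranne's algorithm meets the bound. A positive parameter is \defterm{moderate} if it and its reciprocal are $(L/\eps)^{O(1)}$, and $\Ot(\cdot)$ hides moderate factors. ``With high probability'' means with probability at least $1-N^{-c}$ for any desired constant $c$. The choice of $c$ affects only constant factors, so we may take a union bound over all the events below.

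We write $f(v)$ for $f(\{v\})$, and $f(v\mid S)=f(S+v)-f(S)$. The \defterm{volume} of $f$ is $\vol(f)=\sum_v f(v)$. For a vector $d$ we write $d(S)=\sum_{v\in S}d_v$. A set $X$ \defterm{splits} $S$ if $S\cap X$ and $S\setminus X$ are both nonempty. \defterm{Contracting} disjoint sets to single elements gives a symmetric submodular function, each query to which is one query to $f$. A cut survives the contraction if it splits none of the sets. Contraction does not increase the volume, because $f$ is subadditive. Symmetry and submodularity also give $|f(v\mid S)|\le f(v)$ and
\begin{equation}\label{eq:posi}
f(A\setminus B)+f(B\setminus A)\le f(A)+f(B).
\end{equation}

For pairwise disjoint $A,B,Z$, the \defterm{interaction} of $A$ and $B$ given $Z$ is
\[
I(A;B\mid Z)=f(A\cup Z)+f(B\cup Z)-f(A\cup B\cup Z)-f(Z).
\]
We omit $Z$ when it is empty.

\begin{lemma}\label{lem:basic}
For pairwise disjoint $A,B,B',Z$ the following hold.
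\begin{enumerate}
\item[(a)] $I(A;B\mid Z)\ge0$, and $I(A;B\cup B'\mid Z)=I(A;B\mid Z)+I(A;B'\mid Z\cup B)$.
\item[(b)] $I(A;B\mid Z)=I(A;B\mid V\setminus(A\cup B\cup Z))$.
\item[(c)] If $A\subseteq X$ and $B\cap X=\emptyset$, then $I(A;B\mid Z)\le I(X;V\setminus X)=2f(X)$.
\end{enumerate}
\end{lemma}

The \defterm{restriction} of $f$ to $C\subseteq V$ is the function $f_C(Y)=I(Y;C\setminus Y)$ on subsets of $C$. It is symmetric and submodular, and vanishes on $\emptyset$. For $Y,D\subseteq C$ and any $X\subseteq V$, the definition and Lemma~\ref{lem:basic} give
\begin{equation}\label{eq:restrict}
f(Y)+f(C\setminus Y)=f(C)+f_C(Y),\qquad f_D(X\cap D)\le f_C(X\cap C)\le2f(X).
\end{equation}
For graphs, the restrictions of a cut to any number of disjoint clusters sum to at most $2f(X)$. This fails for three clusters that share a hyperedge. It does hold for two clusters in general.

\begin{lemma}\label{lem:two}
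If $C$ and $C'$ are disjoint, then $f_C(X\cap C)+f_{C'}(X\cap C')\le2f(X)$ for every $X$.
\end{lemma}

\begin{proof}
Let $\bar X=V\setminus X$, $A'=X\cap C'$ and $B'=\bar X\cap C'$. By Lemma~\ref{lem:basic}(a),
\begin{align*}
2f(X)&=I(X\setminus A';\bar X)+I(A';\bar X\mid X\setminus A')\\
&\ge I(X\cap C;\bar X\cap C)+I\big(A';B'\mid (X\setminus A')\cup(\bar X\setminus B')\big).
\end{align*}
The last conditioning set is $V\setminus(A'\cup B')$. By Lemma~\ref{lem:basic}(b) the last term equals $I(A';B')$.
\end{proof}

Let $Y$ and $Y'$ be disjoint sets, each with a linear order. Their \defterm{grid} has a cell for each pair $(u,v)\in Y\times Y'$, of weight
\[
I(u;v\mid Y_{<u}\cup Y'_{<v}),
\]
where $Y_{<u}$ is the set of elements that precede $u$ in $Y$. By Lemma~\ref{lem:basic}(a), the weight of a rectangle of consecutive rows and columns is a single interaction, and so takes four queries to compute. The total weight is $I(Y;Y')$. The row or column of an element $v$ has weight at most $2f(v)$, by Lemma~\ref{lem:basic}(c). By repeatedly halving a rectangle we can sample a cell with probability proportional to its weight using $O(L)$ queries.

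We use three known algorithms. The first is polynomial time SFM \cite{GLS}, which we apply only to sets of moderate size. The second is expander decomposition of an explicit graph, which follows from \cite{LR} and makes no queries.

\begin{lemma}\label{lem:expander}
Let $H$ be a multigraph on a set $C$ with positive integer vertex weights $d$, where $d(C)\le 11N$, and let $\beta>0$. In polynomial time one can partition $C$ so that at most $\beta\, d(C)$ edges join different parts, and for each part $D$ and each $S\subseteq D$ at least $\psi\min\{d(S),d(D\setminus S)\}$ edges join $S$ to $D\setminus S$. Here $\psi=\beta/\Theta(L^2)$.
\end{lemma}

The third is subgradient descent on the Lov\'asz extension, as in \cite{HK}, with its dual certificate.

\begin{lemma}\label{lem:descent}
Let $h$ be submodular on $U$, with $h(\emptyset)=0$ and $|h(v\mid S)|\le b_v$ for all $v$ and $S$, where $b_v>0$. With $O(r|U|)$ queries one can find $S\subseteq U$ and $y\in\mathbb{R}^U$ such that $y(A)\le h(A)$ for all $A\subseteq U$, and $h(S)\le\sum_v\min\{y_v,0\}+b(U)/\sqrt r$.
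\end{lemma}

\section{Unbalanced clusters}\label{sec:clusters}

Fix a threshold $\tau>0$ with $\vol(f)\le10\tau n$. Give each element the weight $d_v=1+\lfloor f(v)/\tau\rfloor$. Then $f(v)\le\tau d_v$ and $d(V)\le11n$. In this section we prove the following.

\begin{theorem}\label{thm:clusters}
For every moderate $\rho\le1$ there is a moderate integer $k=k(\rho)\ge L$ and an algorithm with the following properties. It makes $\Ot(n)$ queries, and it either reports failure or returns a partition $\C$ of $V$ with $\sum_{C\in\C}f(C)\le\rho\tau n$. With high probability it does not fail. For any fixed $X$ with $f(X)\le\tau$, with high probability
\[
\min\{d(C\cap X),\,d(C\setminus X)\}\le k\qquad\text{for all }C\in\C.
\]
\end{theorem}

\subsection{Random grids and small cuts}

A cell $(u,v)$ \defterm{crosses} a set $P$ if exactly one of $u,v$ lies in $P$. For a graph, the cells that cross $P$ have total weight at most $f_C(P)$. For a general function the weight of a cell depends on the orders, and this bound can fail. The next lemma is our substitute.

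\begin{lemma}\label{lem:crossing}
Let $Y,P\subseteq C$, where $f_C(P)\le2\tau$ and $q=d(P)\ge1$. Order $Y$ and $C\setminus Y$ independently and uniformly at random. Then the cells of their grid that cross $P$ have expected total weight $O(\tau q^{3/4}\sqrt L)$.
\end{lemma}

\begin{proof}
For $z\in\mathbb{R}^C$ with distinct coordinates, let $W(z)$ be the total weight of the crossing cells when $Y$ and $C\setminus Y$ are sorted by $z$. Let $z$ have independent standard normal coordinates. We have to bound $\E W(z)$. The plan is to show that shifting the coordinates in $P$ slightly changes the expectation very little, and that $W$ is small on average over such shifts.

Each crossing cell lies in the row or column of an element of $P$, so $0\le W\le2\tau q$. Let $\sigma=q^{-3/4}$. For $0\le\xi\le\sigma$, Pinsker's inequality bounds the total variation distance between $z$ and $z+\xi\mathbf 1_P$ by $\xi\sqrt{|P|}/2\le q^{-1/4}/2$. Therefore
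\begin{equation}\label{eq:shift}
\E W(z)\le\tau q^{3/4}+\frac1\sigma\,\E\int_0^\sigma W(z+\xi\mathbf 1_P)\,d\xi .
\end{equation}
Let $\Gamma=1+2\max_w|z_w|$, so that $\E\Gamma=O(\sqrt L)$. We claim that for each $z$ with distinct coordinates,
\begin{equation}\label{eq:integral}
\int_0^\sigma W(z+\xi\mathbf 1_P)\,d\xi\le2\Gamma f_C(P).
\end{equation}
Substituting this in \eqref{eq:shift} proves the lemma.

To prove the claim, let $x(\xi,t)=z+\xi\mathbf 1_P+t\mathbf 1_Y$. Consider a pair $u\in Y$, $v\in C\setminus Y$ that crosses $P$. In the $(\xi,t)$-plane, the equation $x_u=x_v$ defines the line
\[
\ell_{uv}:\qquad t=z_v-z_u+\xi\big(\mathbf 1_P(v)-\mathbf 1_P(u)\big),
\]
which has slope $1$ or $-1$. Along this line, another element $w$ ties with $u$ and $v$ at most once, since $x_w-x_u$ is affine in $\xi$ and nonzero at $\xi=0$. At the remaining points of the line define
\[
\omega_{uv}=I\big(u;v\mid\{w\in C:x_w<x_u\}\big).
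\]
Apart from finitely many values of $\xi$ and $t$, this number is the weight of a cell in two different grids.
\begin{itemize}
\item Fix $\xi$. The orders that $x$ induces within $Y$ and within $C\setminus Y$ do not depend on $t$, and $\omega_{uv}$ is the weight of the cell $(u,v)$ in their grid. Hence $\sum_{uv}\omega_{uv}=W(z+\xi\mathbf 1_P)$, where each term is evaluated at the point of $\ell_{uv}$ with this $\xi$.
\item Fix $t$. The orders that $x$ induces within $P$ and within $C\setminus P$ do not depend on $\xi$, and $\omega_{uv}$ is the weight of the cell of the pair $\{u,v\}$ in their grid. Different pairs give different cells. Hence $\sum_{uv}\omega_{uv}\le f_C(P)$, where each term is evaluated at the point of $\ell_{uv}$ with this $t$.
\end{itemize}
Since the slopes are $\pm1$, integrating along $\ell_{uv}$ with respect to $\xi$ is the same as integrating with respect to $t$. A point of $\ell_{uv}$ with $0\le\xi\le\sigma\le 1$ has $|t|\le\Gamma$. As $\omega_{uv}\ge0$,
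\[
\int_0^\sigma W(z+\xi\mathbf 1_P)\,d\xi=\sum_{uv}\int_0^\sigma\omega_{uv}\,d\xi\le\sum_{uv}\int_{-\Gamma}^{\Gamma}\omega_{uv}\,dt\le2\Gamma f_C(P).\qedhere
\]
\end{proof}

\subsection{Splitting or shrinking a cluster}

Let $\Delta$ and $s$ be integers that are sufficiently large constant multiples of $L$. Let $c_1$ be a constant that is sufficiently large in terms of these multiples. Put
\[
\gamma=\frac{\rho}{c_1L},\qquad T=1+\Big\lceil\frac{2\Delta\log_2(11N)}{\gamma^2}\Big\rceil,\qquad\beta=\frac{\gamma^2}{2T},\qquad k=\Big\lceil\Big(\frac{c_1T\sqrt L}{\psi\gamma}\Big)^4\Big\rceil,
\]
where $\psi$ is given by Lemma~\ref{lem:expander}. All of these are moderate, and $k\ge\max\{L,\gamma^{-2}\}$.

A \defterm{step} on a cluster $C$ with $d(C)>k$ starts with the empty multigraph $H$ on $C$. It repeats the following round at most $T$ times, and fails if all $T$ rounds are completed.
\begin{enumerate}
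\item Partition $H$ by Lemma~\ref{lem:expander}. If some part $C'$ has $d(C')\ge(1-\gamma)d(C)$, stop and \defterm{shrink} $C$ to $C'$. Each element of $C\setminus C'$ becomes a singleton cluster.
\item Otherwise choose a union $Y$ of parts such that $Y$ and $C\setminus Y$ both have weight at least $\gamma d(C)$. (Take the heaviest part if it weighs at least $\gamma d(C)$, and otherwise add parts greedily.) If $f_C(Y)\le\gamma^2\tau d(C)$, stop and \defterm{split} $C$ into $Y$ and $C\setminus Y$.
\item Otherwise order $Y$ and $C\setminus Y$ at random. Sample $m=\lceil\gamma^2d(C)\rceil$ cells of their grid independently, with probability proportional to weight, and add them to $H$ as edges.
\end{enumerate}
A step makes $\Ot(d(C))$ queries. In item 3 we have $m\le2\gamma^2d(C)<2f_C(Y)/\tau$, and the grid has total weight $f_C(Y)$. So, given the orders,
\begin{equation}\label{eq:rate}
\text{a cell of weight $w$ is sampled at most $2w/\tau$ times in expectation.}
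\end{equation}

The next proof is a variant of the entropy argument in \cite{KKOV}.

\begin{lemma}\label{lem:terminate}
With high probability a step does not fail.
\end{lemma}

\begin{proof}
Let $Y_t$ be the set chosen in round $t$, and let $M_t$ be the edges added in that round. By \eqref{eq:rate}, an element $v$ has expected degree at most $4d_v$ in $M_t$. By a Chernoff bound, with high probability its degree is at most $\Delta d_v$ for all $v$ and $t$. Assume this, and suppose that all $T$ rounds are completed.

Let $\mathcal P_t$ be the partition of $C$ generated by $Y_{t+1},\dots,Y_T$, with $\mathcal P_T=\{C\}$. For each $t'>t$, at most $\beta d(C)$ edges of $M_t$ cross $Y_{t'}$. Since $T\beta d(C)\le m/2$, at least $m/2$ edges of $M_t$ lie inside parts of $\mathcal P_t$. Such an edge in a part $D$ joins $D\cap Y_t$ to $D\setminus Y_t$. The degree bound now gives
\[
\sum_{D\in\mathcal P_t}\min\{d(D\cap Y_t),\,d(D\setminus Y_t)\}\ge\frac m{2\Delta}\ge\frac{\gamma^2d(C)}{2\Delta}.
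\]
The potential $\sum_{D}d(D)\log_2d(D)$ falls by at least the left side when we pass from $\mathcal P_t$ to $\mathcal P_{t-1}$. It always lies between $0$ and $d(C)\log_2(11N)$. Hence $T\le2\Delta\log_2(11N)/\gamma^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
Start with the single cluster $V$. A cluster is final if it is a singleton, if it has weight at most $k$, or if it was obtained by a sequence of steps that includes $s$ shrinks. Apply a step to a cluster that is not final, until all are final.

\emph{Queries.} A split reduces the weight of each side by a factor of at least $1-\gamma$. So an element takes part in at most $\ell=s+\ln(11N)/\gamma+1$ steps, and the total number of queries is $\Ot(\ell\, d(V))=\Ot(n)$. By Lemma~\ref{lem:terminate}, with high probability no step fails.

\emph{Total value.} Initially $\sum_Cf(C)=f(V)=0$. By \eqref{eq:restrict}, a split raises the sum by $f_C(Y)\le\gamma\tau\min\{d(Y),d(C\setminus Y)\}$. An element is on the lighter side at most $\log_2 d(V)$ times, so all splits together contribute at most $\gamma\tau d(V)\log_2d(V)$. Separating one element $v$ from a cluster raises the sum by at most $2f(v)\le 2\tau d_v$, so a shrink raises it by at most $2\gamma\tau d(C)$. All shrinks together contribute at most $2\gamma\tau s\,d(V)$. For large $c_1$ the total is at most $\rho\tau n$.

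\emph{Unbalance.} Fix $X$ with $f(X)\le\tau$, and let $q(C)=\min\{d(C\cap X),d(C\setminus X)\}$. This does not increase when we pass to a subset of $C$. Consider a step on $C$, and let $P$ be the lighter of $C\cap X$ and $C\setminus X$. Call the step \emph{bad} if $q(C)>k$ and more than $\psi q(C)/2$ edges of $H$ cross $P$ at the end of the step.

We have $f_C(P)\le2\tau$ by \eqref{eq:restrict}. In each round $Y$ is chosen before the random orders. So Lemma~\ref{lem:crossing} and \eqref{eq:rate} bound the expected number of crossing edges by $O(Tq(C)^{3/4}\sqrt L)$. By Markov's inequality and the choice of $k$, a step is bad with probability at most $\gamma$, conditional on all earlier steps.

If $q(C)>k$ and a step that is not bad shrinks $C$ to $C'$, then Lemma~\ref{lem:expander} shows that at least $\psi q(C')$ edges cross $P$. Thus $q(C')\le q(C)/2$.

Now follow the cluster of a fixed element. The number of its bad steps is dominated by a binomial variable with mean $\gamma\ell\le\ln(11N)+2$, where we use $\gamma s\le1$. With high probability this number is at most $c_0L$, for a constant $c_0$ that does not depend on $s$. Choose $s\ge c_0L+\log_2(11N)$. If the final cluster had $q>k$, it would have come from $s$ shrinks, each applied to a cluster with $q>k$. At least $\log_2(11N)$ of them would have halved $q$, which is impossible.
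\end{proof}

\section{Local cuts}\label{sec:local}

We next search for a small side of a cut with a number of queries that is only logarithmic in the size of the cluster. The idea is to sample an element that interacts with a given element $v$, in the function obtained by minimizing over all elements sampled so far.

\begin{lemma}\label{lem:local}
Let $g$ be symmetric and submodular on $C$, with $g(\emptyset)=0$ and $|C|\le N$. Let $u,v\in C$ be distinct, let $\theta>0$, and let $k$ and $\eta\le1$ be moderate. There is a test that makes $\Ot(1)$ queries and returns either nothing or a set $Q$ with $v\in Q$, $u\notin Q$ and $g(Q)\le(1+\eta)\theta$. If some $P$ has $v\in P$, $u\notin P$, $|P|\le k$ and $g(P)\le\theta$, then the test returns a set with high probability.
\end{lemma}

\begin{proof}
We maintain a set $Z\subseteq C\setminus\{u,v\}$, initially empty. For $S\subseteq C\setminus Z$ define
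\[
G(S)=\min_{A\subseteq Z}g(S\cup A).
\]
Then $G$ is symmetric and submodular on $C\setminus Z$, and $G(\emptyset)=0$. One value of $G$ takes $(|Z|+1)^{O(1)}$ queries by SFM. Repeat the following $O((k+L)/\eta)$ times. If $G(v)\le(1+\eta)\theta$, return a set that attains $G(v)$. Otherwise order $C\setminus Z-v$ arbitrarily, and sample a cell $(v,w)$ of the grid of $\{v\}$ and $C\setminus Z-v$ for the function $G$. If $w\ne u$, add $w$ to $Z$. This takes $\Ot(1)$ queries in all.

Suppose that $P$ exists, and consider an iteration that does not return. Let $B=P\setminus Z-v$, so that $G(B+v)\le g(P)\le\theta$. Let $E_w$ and $F_w$ be the sets of elements before and after $w$ in the order. We add the elements of $B$ to $\{v\}$ once in forward order and once in reverse order. Submodularity gives
\[
G(B+v)-G(v)\ge\sum_{w\in B}G(w\mid E_w+v),\qquad G(B+v)-G(v)\ge\sum_{w\in B}G(w\mid F_w+v).
\]
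By symmetry $G(w\mid F_w+v)=-G(w\mid E_w)$. Adding the two inequalities,
\[
\sum_{w\in B}\big(G(w\mid E_w)-G(w\mid E_w+v)\big)\ge2\big(G(v)-\theta\big).
\]
The term for $w$ is the weight of the cell $(v,w)$, and the grid has total weight $2G(v)$. So the sampled element lies in $B$ with probability at least $1-\theta/G(v)\ge\eta/2$, and in that case it joins $Z$. This can happen at most $k$ times. By a Chernoff bound, with high probability the test returns a set before its iterations run out.
\end{proof}

\begin{lemma}\label{lem:refine}
Let $\C$ be a partition of $V$, let $\theta>0$, and let $k$ and $\eta\le1$ be moderate. With $\Ot(n)$ queries one can compute a refinement $\D$ of $\C$ such that
\[
\sum_{D\in\D}f(D)\le\sum_{C\in\C}f(C)+(1+\eta)\theta|\D|.
\]
Moreover, fix $X$ with $\min\{|C\cap X|,|C\setminus X|\}\le k$ for all $C\in\C$. With high probability, for every $C\in\C$ with $f_C(X\cap C)\le\theta$, the set $X$ splits no part of $\D$ inside $C$.
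\end{lemma}

\begin{proof}
Start with $\D=\C$ and with all elements unmarked. While there is an unmarked element $v$, let $D\in\D$ and $C\in\C$ be the sets that contain it. If $D$ has no marked element, mark $v$. Otherwise take a marked $u\in D$ and run the test of Lemma~\ref{lem:local} on $g=f_C$ twice, the second time with $u$ and $v$ exchanged. If either test returns a set $Q$, replace $D$ by $D\cap Q$ and $D\setminus Q$. Otherwise mark $v$.

Each iteration marks an element or creates a part, so there are at most $2n$ iterations. By \eqref{eq:restrict}, creating a part raises $\sum_Df(D)$ by $f_D(Q\cap D)\le f_C(Q)\le(1+\eta)\theta$.

Suppose $f_C(X\cap C)\le\theta$. If $X$ separates a tested pair $u,v\in C$, then the smaller of $C\cap X$ and $C\setminus X$ can serve as $P$ in one of the two tests, and with high probability $v$ is not marked in that iteration. By induction, the marked elements of each part inside $C$ lie on one side of $X$. In the end all elements are marked.
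\end{proof}

\section{Global minimum cut}\label{sec:global}

An \defterm{instance} is a pair $(f,\tau)$, where $f$ is a contraction of the input and $\tau>0$. It is \defterm{feasible} if $f$ has a cut of value at most $\tau$. The bounds on sizes and on queries below do not depend on feasibility. Let $\eta=\eps/(c_2L)$ for a sufficiently large constant $c_2$.

\subsection{Reducing the volume}

Theorem~\ref{thm:clusters} requires the volume to be $O(\tau n)$. We reach this in two stages. The first stage also estimates $\lambda(f)$.

\begin{lemma}\label{lem:crude}
Let $f$ be the input function. With $O(NL)$ queries one can find a cut whose value $\hat\lambda$ is at most $2N\lambda(f)$. With no further queries one can then find, for any $\tau>0$ with $\tau\ge\hat\lambda/(2N)$, a contraction of volume at most $2N^2\tau$ in which all cuts of value at most $\tau$ survive.
\end{lemma}

\begin{proof}
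We contract one pair at a time until a single element remains. At stage $i$, let $v_i$ be a current element of largest value, and let $a_i$ be that value. The grid of $\{v_i\}$ and the other elements has weight $2a_i$. Binary search, always keeping the heavier half, finds a cell $(v_i,u_i)$ of weight at least $a_i/N$. Contract $v_i$ with $u_i$.

By Lemma~\ref{lem:basic}(c), a cut that is first destroyed at stage $i$ has value at least $a_i/(2N)$. Every cut is destroyed at some stage, so $\hat\lambda=\min_ia_i\le2N\lambda(f)$. Given $\tau$, take the function at the start of the first stage with $a_i\le2N\tau$.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $(f,\tau)$ be an instance with $\vol(f)\le2N^2\tau$. With $\Ot(n)$ queries one can find, with high probability, a contraction $f'$ on $n'$ elements such that $\vol(f')\le10\tau n'$, and $(f',\tau)$ is feasible if $(f,\tau)$ is.
\end{lemma}

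\begin{proof}
While $\vol(f)>10\tau n$, where $n$ is the current size, let $\tau'=\vol(f)/(10n)$. Apply Theorem~\ref{thm:clusters} with threshold $\tau'$ and $\rho=1$. Then apply Lemma~\ref{lem:refine} with $\theta=2\tau'$ and with $1$ in place of $\eta$, and contract all parts. The new volume is at most $\tau'n+4\tau'n=\vol(f)/2$, so there are $O(L)$ iterations. A fixed cut $X$ of value at most $\tau$ has $f_C(X\cap C)\le2\tau\le\theta$ for every cluster $C$. With high probability it splits no part, and so it survives.
\end{proof}

\subsection{Reducing the number of elements}

We use Theorem~\ref{thm:clusters} at two scales. Let
\[
\rho_1=\frac{\eta}{10L},\qquad k_1=k(\rho_1),\qquad\rho_2=\frac{\eta}{24k_1}\le\rho_1,\qquad k_2=k(\rho_2),\qquad n_0=20+3(k_1+k_2).
\]
These numbers are moderate.

\begin{theorem}\label{thm:reduce}
Let $(f,\tau)$ be an instance with $n>n_0$ and $\vol(f)\le10\tau n$. With $\Ot(n)$ queries one can find, with high probability, one of the following.
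\begin{enumerate}
\item[(i)] A cut of value at most $(1+2\eta)\tau$.
\item[(ii)] One or two contractions of $f$, each with at most $0.8n$ elements and with at most $(1+1/L)n$ elements in total. If $(f,\tau)$ is feasible, then one of them has a cut of value at most $(1+2\eta)\tau$.
\end{enumerate}
\end{theorem}

\begin{proof}
Compute partitions $\C_1$ and $\C_2$ by Theorem~\ref{thm:clusters} with parameters $\rho_1$ and $\rho_2$. If the instance is feasible, fix a cut $X$ with $f(X)\le\tau$, and assume that the guarantee for $X$ holds in both partitions.

\smallskip\noindent
\emph{Case 1: one of the partitions, call it $\C$, has no cluster with more than $2n/3$ elements.}
Refine $\C$ to $\D$ by Lemma~\ref{lem:refine} with $\theta=\tau$. Every part is a cut. If some part has value at most $(1+2\eta)\tau$, return it. Otherwise
\[
(1+2\eta)\tau|\D|\le\sum_{D\in\D}f(D)\le\rho_1\tau n+(1+\eta)\tau|\D|,
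\]
so $|\D|\le n/(10L)$.

Divide the clusters into two groups that each cover at most $2n/3$ elements. (One group is the largest cluster if it has at least $n/3$ elements, and is otherwise formed greedily.) For each group, form the function in which the parts of $\D$ inside that group are contracted and the other elements are left alone. Each function has at most $2n/3+|\D|\le0.8n$ elements, and together they have at most $n+|\D|$.

By Lemma~\ref{lem:two}, at most one cluster $C$ has $f_C(X\cap C)>\tau$. One of the groups contains no such cluster. By Lemma~\ref{lem:refine}, with high probability $X$ splits no part in that group, and so it survives in the corresponding function.

\smallskip\noindent
\emph{Case 2: there are clusters $C_1\in\C_1$ and $C_2\in\C_2$ with more than $2n/3$ elements each.}
Let $B=C_1\cap C_2$, so that $|B|>n/3$. Replacing $X$ by its complement if necessary, assume that $d(X\cap C_2)\le k_2$. Then $|X\cap B|\le k_1$. Indeed, otherwise $|C_1\setminus X|\le k_1$, which would give $|B|\le k_1+k_2<n/3$.

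First list the elements of $V$ in any order. Run the test of Lemma~\ref{lem:local} on $g=f$, with $k=k_2$ and $\theta=\tau$, for each consecutive pair in both directions. If any test returns a cut, we have outcome (i). If $X\subseteq C_2$, then $|X|\le k_2$ and $X$ separates some consecutive pair, so this happens with high probability. We may therefore assume that $X\not\subseteq C_2$.

We now trim $C_2$ to a set that can be contracted. Let
\[
\mu=\frac{\eta\tau}{k_1},\qquad\alpha=\frac{\eta}{k_2},\qquad\zeta=\frac{\alpha\eta}{72k_1(k_2+1)},\qquad D_0=C_2.
\]
For $j=0,1,\dots,k_2$, consider the submodular function
\[
h_j(S)=f(D_j\setminus S)-f(D_j)+\mu|S\cap B|,\qquad S\subseteq D_j.
\]
The marginal values of $v$ are at most $2\tau d_v$ in absolute value, and these bounds sum to at most $22\tau n$. Apply Lemma~\ref{lem:descent} with $r=\lceil(22/\zeta)^2\rceil$. We obtain a set $S_j$ and a vector $y^j$ such that $y^j(A)\le h_j(A)$ for all $A\subseteq D_j$, and
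\begin{equation}\label{eq:gap}
h_j(S_j)\le\sum_{v\in D_j}\min\{y^j_v,0\}+\zeta\tau n.
\end{equation}
Put
\[
E_j=\{v\in D_j\setminus S_j:y^j_v<-\alpha\tau d_v\},\qquad R_j=S_j\cup E_j,\qquad D_{j+1}=D_j\setminus R_j.
\]
Let $D=D_{k_2+1}$, and return the function in which $D$ is contracted. All of this takes $\Ot(n)$ queries.

\emph{The set $D$ is large.} We have $h_j(S_j)\ge y^j(S_j)\ge\sum_{v\in S_j}\min\{y^j_v,0\}$. Comparing with \eqref{eq:gap} gives $d(E_j)\le\zeta n/\alpha$. Also $h_j(S_j)\le\zeta\tau n$ by \eqref{eq:gap}. Hence
\[
h_j(R_j)\le h_j(S_j)+2\tau d(E_j)\le3\zeta\tau n/\alpha.
\]
The sum of the values $h_j(R_j)$ telescopes to $f(D)-f(C_2)+\mu|B\setminus D|$. Since $f(D)\ge0$ and $f(C_2)\le\rho_2\tau n$,
\[
|B\setminus D|\le\Big(\rho_2+\frac{3(k_2+1)\zeta}{\alpha}\Big)\frac{k_1n}{\eta}=\frac n{12}.
\]
Thus $|D|>n/4$, and the contraction has at most $3n/4+1\le0.8n$ elements.

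\emph{A small cut survives.} The $k_2+1$ sets $R_j$ are disjoint subsets of $C_2$, and $|X\cap C_2|\le k_2$. So $R_j\cap X=\emptyset$ for some $j$. Let $P=X\cap D_j$. Every $v\in P$ has $y^j_v\ge-\alpha\tau d_v$, and therefore
\[
h_j(P)\ge y^j(P)\ge-\alpha\tau k_2=-\eta\tau.
\]
As $\mu|P\cap B|\le\eta\tau$, this says that $f(D_j\setminus X)\ge f(D_j)-2\eta\tau$. By \eqref{eq:posi},
\[
f(X\setminus D_j)\le f(X)+f(D_j)-f(D_j\setminus X)\le(1+2\eta)\tau.
\]
The set $X\setminus D_j$ is nonempty because $X\not\subseteq C_2$, and it is disjoint from the nonempty set $D$. So it is a cut that survives the contraction of $D$.
\end{proof}

\subsection{The approximation scheme}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:crude}. If $\hat\lambda=0$, return the corresponding cut. Otherwise consider the thresholds
\[
\tau_j=(1+\eta)^j\,\hat\lambda/(2N),\qquad 0\le j\le\lceil\log_{1+\eta}(2N)\rceil.
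\]
One of them lies in $[\lambda(f),(1+\eta)\lambda(f)]$. For each $\tau_j$, take the contraction given by Lemma~\ref{lem:crude} and process it with threshold $\tau_j$ as follows.

To process $(f,\tau)$, first apply Lemma~\ref{lem:volume}. If one element remains, stop. If at most $n_0$ remain, find a minimum cut by Queyranne's algorithm, with $O(n_0^2)$ queries per element, and record it. Otherwise apply Theorem~\ref{thm:reduce}. In outcome (i) record the cut. In outcome (ii) process each contraction recursively with threshold $(1+2\eta)\tau$. We abandon an instance if a subroutine reports failure. In the end we return the best cut recorded, or the cut from Lemma~\ref{lem:crude} if that is better.

The hypothesis $\vol(f)\le2N^2\tau$ of Lemma~\ref{lem:volume} holds throughout, because volumes do not increase and thresholds do not decrease. The recursion has depth $O(L)$. The instances at any one depth have at most $(1+1/L)^{O(L)}N=O(N)$ elements in total. There are $O(L/\eta)$ initial thresholds, so the total number of queries is $\Ot(N)$. Since $\eps\ge1/N$, all other work takes time polynomial in $N$.

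Consider an initial threshold in $[\lambda(f),(1+\eta)\lambda(f)]$. Its instance is feasible. With high probability, every feasible instance in the recursion either records a cut of value at most $1+2\eta$ times its threshold, or has a feasible child. So some recorded cut has value at most $(1+2\eta)^{O(L)}\lambda(f)$. This is at most $(1+\eps)\lambda(f)$ when $c_2$ is large enough.
\end{proof}

\appendix
\section{Interactions, Restrictions, and Grids (deferred proofs)}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
In (a), nonnegativity is submodularity, and the identity follows by expanding both sides. Since $I$ is symmetric in its first two arguments, the identity holds for either of them. In particular $I$ is nondecreasing in each.

For (b), let $Z'=V\setminus(A\cup B\cup Z)$. The complements of $A\cup Z$, $B\cup Z$, $A\cup B\cup Z$ and $Z$ are $B\cup Z'$, $A\cup Z'$, $Z'$ and $A\cup B\cup Z'$. Now use the symmetry of $f$.

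For (c), let $Z_1=Z\cap X$ and $Z_2=Z\setminus X$. By (a),
\[
2f(X)=I(X;V\setminus X)\ge I(Z_1\cup A;Z_2\cup B)\ge I(A;Z_2\cup B\mid Z_1)\ge I(A;B\mid Z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expander}]
The sparsity of a cut $(S,D\setminus S)$ of $H[D]$ is its number of edges divided by $\min\{d(S),d(D\setminus S)\}$. The algorithm of Leighton and Rao \cite{LR} for vertex weighted graphs finds, in polynomial time, a cut whose sparsity is within a factor $\kappa=O(L)$ of the minimum. Let $\psi=\beta/(\kappa\log_2(11N))$. Starting from $\{C\}$, divide a part whenever the cut found in it has sparsity less than $\kappa\psi$. In a part that is not divided, every cut has sparsity at least $\psi$. Charge the edges of each dividing cut to its lighter side. A vertex is on the lighter side at most $\log_2d(C)$ times, so at most $\kappa\psi\,d(C)\log_2d(C)\le\beta d(C)$ edges are cut.
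\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Start with $x^1=0\in[0,1]^U$. For $t=1,\dots,r$, sort $U$ by decreasing $x^t$, and let $y^t_v$ be the marginal value of $v$ with respect to the elements before it. By submodularity $y^t(A)\le h(A)$ for all $A$. Moreover $\langle y^t,x^t\rangle$ is a convex combination of the values of $h$ on the prefixes of this order, including the empty prefix. Let $x^{t+1}_v$ be the point of $[0,1]$ nearest to $x^t_v-y^t_v/(b_v\sqrt r)$. For every $a\in[0,1]$,
\[
(x^{t+1}_v-a)^2\le(x^t_v-a)^2-\frac{2y^t_v(x^t_v-a)}{b_v\sqrt r}+\frac1r.
\]
Summing over $t$ gives $\sum_ty^t_v(x^t_v-a)\le b_v\sqrt r$. Let $y$ be the average of the vectors $y^t$, and let $S$ be the prefix of least value among all those evaluated. Take $a=1$ if $y_v<0$ and $a=0$ otherwise, and sum over $v$. This gives
\[
h(S)\le\frac1r\sum_t\langle y^t,x^t\rangle\le\sum_v\min\{y_v,0\}+\frac{b(U)}{\sqrt r}.\qedhere
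\]
\end{proof}

\end{document}
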